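\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sing}{\operatorname{Sing}}

\title[The dimension of the Hilbert scheme of space curves]
{The dimension of the Hilbert scheme\\ of smooth space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C05; Secondary 14H50, 14J26}
\keywords{Hilbert scheme, space curve, del Pezzo surface, non-reduced component}

\begin{document}

\begin{abstract}
We compute the dimension of the Hilbert scheme of smooth connected curves
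of degree $d$ and genus $g$ in $\PP^3$ for all but $O(d^{3/2})$ of the
roughly $d^2/6$ genera occurring in degree $d$.
It equals $d+g+12+2\sigma$, where $\sigma$ is the largest degree of a
del Pezzo surface carrying a curve with these invariants.
We also show that, for asymptotically at least three quarters of the
genera, every component of maximal dimension is generically non-reduced.
The proofs combine the instability of normal bundles in large families
with adjunction theory on surfaces.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The memoirs of Halphen \cite{Halphen} and Noether \cite{Noether} ask which
degrees and genera occur for space curves, and on how many parameters
these curves depend.
We write $H(d,g)$ for the Hilbert scheme of smooth connected curves of
degree $d$ and genus $g$ in $\PP^3$, and put
\[
G_s=G_s(d):=1+\frac{d(d-s)}{2s}.
\]
Gruson and Peskine \cite{GP} answered the first question:
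$H(d,g)$ is nonempty for $0\le g\le G_3$, and curves of larger genus lie
on planes or quadrics. This paper concerns the second question.

\begin{prob}
\label{prob:dimension}
Determine $\dim H(d,g)$ for $g\le G_3$, and describe the irreducible
components of this dimension.
\end{prob}

Every component has dimension at least $4d$, and Ein \cite{Ein} proved that
$H(d,g)$ is irreducible of dimension $4d$ if $d\ge g+3$.
Better lower bounds for large $g$ are given in \cite{Chen}, and the largest
families of a given degree, with no condition on the genus, are found in
\cite{EH}.
For $d>9$, the maximal families of curves on smooth cubic surfaces have
dimension $d+g+18$ (see \cite{Kleppe}).
Ellia \cite{Ellia} and Dolcetti--Pareschi \cite{DP} obtained components of
dimension $d+g+20$ by projecting curves on quartic del Pezzo surfaces.
These results on components, like those of \cite{KO}, begin with curves on a
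surface of small degree. For Problem~\ref{prob:dimension} one has to bound
all components, including those whose members lie only on singular surfaces
of large degree.

Let $\sigma(d,g)$ be the largest $s\in\{3,\dots,9\}$ such that some smooth
anticanonically embedded del Pezzo surface of degree $s$ contains a smooth
connected curve of degree $d$ and genus $g$, if there is such an $s$.
By \cite{GP}, a smooth cubic surface contains such a curve, and so
$\sigma(d,g)$ is defined, whenever $d^{3/2}/\sqrt3-d+1<g\le G_3$.
We have to set aside certain genera of curves on Veronese surfaces and scrolls.

\begin{dfn}
\label{dfn:exceptional}
A pair $(d,g)$ is \emph{exceptional} if $g=(d-2)(d-4)/8$, or if there are
integers $s\ge2$, $\gamma\ge0$ and $k$ with $g/d\le k\le d$ such that
\begin{equation}
\label{eqn:exceptional}
g=(k-1)(d-1)-s\binom k2+k\gamma,
\qquad (k-6)(s+2\gamma-2)<d.
\end{equation}
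\end{dfn}

\begin{thm}
\label{thm:main1}
Suppose that $33d\le g\le G_3$ and that $(d,g)$ is not exceptional.
\begin{enumerate}
\item If $\sigma=\sigma(d,g)$ is defined, then
\[
\dim H(d,g)=d+g+12+2\sigma .
\]
A general member of any component of this dimension is an isomorphic
projection of a curve on a del Pezzo surface of degree $\sigma$ in
$\PP^\sigma$.
\item Otherwise, $d+g-8d^2/g<\dim H(d,g)<d+g+18$.
\end{enumerate}
\end{thm}

For fixed $d$, part (1) solves Problem~\ref{prob:dimension} for all but
$O(d^{3/2})$ of the roughly $d^2/6$ values of $g$
(Remark~\ref{rmk:count}). We do not obtain an exact formula for the
remaining values.
Finding $\sigma(d,g)$ is a finite computation, since a del Pezzo surface has
finitely many nef classes of degree $d$. The next theorem gives the answer
in closed form in a wide range.

\begin{thm}
\label{thm:main2}
Suppose that $\sqrt2\,d^{3/2}\le g\le G_3$, and put $\Delta:=d^2-6d-12g+12$.
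\begin{enumerate}
\item If $s\in\{3,4,5\}$ and $G_{s+1}<g\le G_s$, then $\sigma(d,g)=s$.
\item If $g\le G_6$, then $\sigma(d,g)\ge5$.
Equality holds if $\Delta=9^a(3b+2)$ for some integers $a,b\ge0$.
If $\Delta$ is not of this form and $G_7<g\le G_6$, then $\sigma(d,g)=6$.
\end{enumerate}
\end{thm}

Our second subject is the scheme structure of the largest components.
Mumford \cite{Mumford} discovered a generically non-reduced component of
$H(14,24)$, and many others have been found since
(e.g.\ \cite{GP,Kleppe,Ellia,DP,KO}).
For the largest components, this turns out to be the usual behavior.
Exceptional pairs are allowed in the following statement.

\begin{thm}
\label{thm:main3}
Suppose that $33d\le g\le G_3$.
\begin{enumerate}
\item We have $\dim H(d,g)\ge g+d/2$. Every component of dimension at least
$g+d/2$ is generically non-reduced, unless its general member lies on a
smooth quadric or a smooth cubic surface.
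\item If $\sqrt2\,d^{3/2}\le g\le G_4$ and $g$ is not of the form
$(k-1)(d-k-1)$ with $k\in\mathbb Z$, then every component of $H(d,g)$ of
maximal dimension is generically non-reduced.
\end{enumerate}
\end{thm}

Part (2) applies to $d^2/8-O(d^{3/2})$ genera in degree $d$, that is, to
asymptotically three quarters of those which occur.

The proofs start from the dimension of a component.
If it is large, then the normal bundle of each member has a quotient of
small degree, and the members through suitably many points sweep out a
surface. Adjunction theory identifies this surface.
If the surface is singular, then some of its adjoint forms do not come from
moving it, but they still contribute to the tangent space of $H(d,g)$.

In \S\ref{subsec:normal} we prove the instability of the normal bundle.
In \S\ref{subsec:surfaces} we bound families of surfaces in $\PP^3$, and in
\S\ref{subsec:delPezzo} we study curves on del Pezzo surfaces.
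The theorems are proved in \S\ref{sec:proof}, and \S\ref{sec:examples}
contains examples. The ground field is $\mathbb C$.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Normal bundles with many sections}
\label{subsec:normal}

Let $C\subset\PP^3$ be a smooth connected curve of degree $d$ and genus
$g\ge2$, with plane section $H$ and normal bundle $N$.
Since $\det N=K_C+4H$, Riemann--Roch and Serre duality give
\begin{equation}
\label{eqn:duality}
h^0(N)=4d+h^0(N(-4)).
\end{equation}
We begin with a form of Castelnuovo's inequality
(cf.~\cite[Chap.~III]{ACGH}). Put
\[
\varphi(a):=\max\{a+d,\ 2a-g+d+1,\ 3(a-g+1)\}.
\]
This function is convex, and $\varphi(a)=a+d$ for $0\le a\le g-1$.

\begin{lem}
\label{lem:Castelnuovo}
Every line bundle $M$ of degree $a\ge0$ on $C$ satisfies
$3h^0(M)\le\varphi(a)$.
\end{lem}

\begin{proof}
Let $v=h^0(M)$ and $v'=h^0(K_C-M)$, so that $v-v'=a-g+1$.
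The assertion is clear if $vv'=0$. Otherwise it follows from the inequality
\[
\max(v,v')+2\min(v,v')\le g+d-1,
\]
which we now prove. By symmetry we may assume $v\ge v'\ge1$.

The moving part of $|M+H|$ defines a birational morphism and has dimension
$r\ge v+1$. Let $D$ be a general member of the moving part.
It imposes $r$ conditions on $|M+H|$. It imposes $v'$ conditions on
$|K_C-M|$, since a nonzero section vanishing on $D$ would give $v'\ge r+1$.
Moreover $\deg D\ge r+v'$, by Clifford's theorem if $D$ is special and by
Riemann--Roch otherwise.

The monodromy group of $D$ is the full symmetric group
\cite[Chap.~III, \S1]{ACGH}. Hence any $r$ points of $D$ impose independent
conditions on $|M+H|$, and any $v'$ points do so on $|K_C-M|$.
Multiplying sections, we find that any $r+v'-1$ points of $D$ impose
independent conditions on $|K_C+H|$. Since $h^0(K_C+H-D)\ge v'$, we obtain
\[
g+d-1=h^0(K_C+H)\ge r+2v'-1\ge v+2v'.\qedhere
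\]
\end{proof}

\begin{lem}
\label{lem:unstable}
If $g\ge33d$ and $h^0(N)\ge g+d/2$, then there is an exact sequence
$0\to A\to N\to Q\to0$, where $A$ and $Q$ are line bundles and
$h^0(Q)<10d/3$.
\end{lem}

\begin{proof}
By Nagata's theorem \cite{Nagata}, a rank two bundle on $C$ is an extension of
line bundles $Q$ by $A$ with $\deg Q-\deg A\le g$.
Take such an extension for $N$, and put $q=\deg Q$ and $e=\deg N=2g-2+4d$.
Then $e-q\ge(e-g)/2>9d$. We also have $q\ge0$, as $N$ is globally generated.
If $q\ge9d$, then Lemma~\ref{lem:Castelnuovo} and convexity give
\[
3h^0(N)\le\varphi(q)+\varphi(e-q)\le\varphi(9d)+\varphi(e-9d)
=10d+(3g-9d-3),
\]
contrary to the assumption. Thus $q<9d$, and $3h^0(Q)\le q+d<10d$.
\end{proof}

\subsection{Families of surfaces in $\PP^3$}
\label{subsec:surfaces}

Let $S\subset\PP^3$ be an integral surface of degree $s$.
We denote by $\bar Y$ its normalization, by $Y$ the minimal resolution of
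$\bar Y$, and by $f:Y\to\PP^3$ the induced morphism.
We put $K=K_Y$ and $H=f^*\OO_{\PP^3}(1)$.
Since $H$ is nef and big, Kawamata--Viehweg vanishing gives
\begin{equation}
\label{eqn:adjoint}
h^0(K+4H)=\chi(\OO_Y)+2K.H+8s.
\end{equation}

\begin{lem}
\label{lem:adjunction}
One of the following holds.
\begin{enumerate}
\item $K+H$ is nef.
\item $(Y,H)$ is $(\PP^2,\OO(1))$ or $(\PP^2,\OO(2))$.
\item $Y$ is a $\PP^1$-bundle over a curve of genus $\gamma$, its fiber $F$
satisfies $H.F=1$, and we have $s\ge2$ and $K+2H\equiv(s+2\gamma-2)F$.
\end{enumerate}
In particular, $K+2H$ is nef unless $S$ is a plane.
\end{lem}

\begin{proof}
If $K+H$ is not nef, then by the cone theorem it is negative on some
$K$-negative extremal ray. By minimality, $H.E\ge1$ for every $(-1)$-curve
$E$, so the ray is not spanned by such a curve.
Hence either (2) holds, or $Y$ is a $\PP^1$-bundle with $H.F=1$.
In the latter case $S$ is not a plane, and $K+2H\equiv cF$ for some $c$.
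The equality $K^2=8(1-\gamma)$ gives $c=s+2\gamma-2$.
\end{proof}

Pulling back $2$-forms defines a homomorphism
\[
\theta:f^*T_{\PP^3}\simeq f^*\Omega^2_{\PP^3}(4)\longrightarrow\OO_Y(K+4H).
\]
It factors through the normal sheaf $N_f:=f^*T_{\PP^3}/T_Y$, and it vanishes
at the points where $df$ is not injective. Let $\mathcal J$ be its image.
The next lemma is the source of non-reducedness.

\begin{lem}
\label{lem:singular}
If $S$ is singular, then $H^0(Y,\mathcal J)\ne H^0(Y,K+4H)$.
\end{lem}

\begin{proof}
Suppose first that $\bar Y$ is smooth, so that $f$ is finite.
A finite unramified morphism from an irreducible projective surface to
$\PP^3$ is an embedding \cite{FH}. Hence $\theta$ vanishes somewhere.
On the other hand, $K+4H$ is globally generated, by Kodaira vanishing and
Castelnuovo--Mumford regularity \cite[\S1.8]{Laz}. This settles the first case.

Now let $x$ be a singular point of $\bar Y$, with image $p\in\PP^3$.
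Choose a sequence of blow-ups $Y'\to Y$ such that
$\mathfrak m_p\OO_{Y'}=\OO_{Y'}(-Z)$ for a divisor $Z$.
Write $K'=K_{Y'}$, and identify $H^0(Y,K+4H)$ with $H^0(Y',K'+4H)$.
Let $E$ be a component of $Z$ of multiplicity $a$.
Local coordinates centered at $p$ vanish to order at least $a$ along $E$, so
\begin{equation}
\label{eqn:order}
\operatorname{ord}_E\omega\ge2a-1
\qquad\text{for all }\omega\in H^0(Y,\mathcal J).
\end{equation}
We shall find a section of $K'+4H$ violating \eqref{eqn:order}.

The planes through $p$ give a base point free subsystem of $|H-Z|$.
Its general member $\Gamma$ is smooth, contains no curve contracted in
$\PP^3$, and meets $Z_{\mathrm{red}}$ transversally.
Let $Z_x$ be the connected component of $Z$ over $x$.
The number $n:=\Gamma.Z_x=-Z_x^2$ is the multiplicity of the ideal
$\mathfrak m_p\OO_{\bar Y,x}$. As $x$ is singular, $n\ge2$.

Suppose that $\Gamma$ meets a component $E$ of $Z_x$ of multiplicity $a\ge2$.
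Since $H^1(K'+3H)=0$, the restriction map
\[
H^0(Y',K'+3H+\Gamma)\longrightarrow H^0(\Gamma,K_\Gamma+3H)
\]
is surjective, and $K_\Gamma+3H$ is base point free.
As $K'+3H+\Gamma\sim K'+4H-Z$, we get a section of $K'+4H$ of order
$a<2a-1$ along $E$.

Otherwise the scheme $\Gamma\cap Z_x$ consists of $n$ reduced points.
Consider
\[
0\longrightarrow\omega_{Z_x}\longrightarrow\omega_{Z_x}(\Gamma)
\longrightarrow\OO_{\Gamma\cap Z_x}\longrightarrow0.
\]
The coboundary map is dual to the restriction
$H^0(\OO_{Z_x})\to H^0(\OO_{\Gamma\cap Z_x})$, which has rank one because
$Z_x$ is connected. Since $n\ge2$, some section of $\omega_{Z_x}(\Gamma)$ is
nonzero at a point of $\Gamma\cap Z_x$.
The bundle $H$ is trivial on $Z_x$, so
$\omega_{Z_x}(\Gamma)\simeq\OO_{Z_x}(K'+4H)$.
Extend this section by zero to $Z$. It lifts to $Y'$, because
$H^1(K'+4H-Z)=H^1(K'+3H+\Gamma)=0$.
The lift has order zero along a component of $Z_x$, again violating
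\eqref{eqn:order}.
\end{proof}

\begin{lem}
\label{lem:moduli}
Let $B\subset|\OO_{\PP^3}(s)|$ be an irreducible family of integral surfaces,
and let $S$ be a general member. Then $\dim B\le h^0(K+4H)$, and the
inequality is strict if $S$ is singular.
If $H=-K$, then $\dim B\le2s+13$.
\end{lem}

\begin{proof}
After shrinking $B$, we may assume that it is smooth and that the surfaces
$Y$ form a smooth family over it. We then have the characteristic map
$T_{[S]}B\to H^0(N_f)$. Over the smooth locus of $S$, its composite with
$\theta$ sends a tangent vector to the corresponding section of
$N_{S/\PP^3}=\OO_S(s)$. Hence $T_{[S]}B$ injects into both $H^0(N_f)$ and
$H^0(\mathcal J)$, and the first assertion follows from
Lemma~\ref{lem:singular}.

If $H=-K$, then $Y$ is a weak del Pezzo surface of degree $s$.
The Euler sequence gives $h^0(f^*T_{\PP^3})=4s+3$, and we have $h^2(T_Y)=0$
and $\chi(T_Y)=2s-10$. Therefore $h^0(N_f)\le4s+3-\chi(T_Y)=2s+13$.
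\end{proof}

\subsection{Curves on del Pezzo surfaces}
\label{subsec:delPezzo}

Let $Y$ be a del Pezzo surface of degree $s\ge2$
(see \cite[Chap.~8]{Dolgachev}). A \emph{line} on $Y$ is a $(-1)$-curve.
If $s\le7$, a class $D$ is nef if and only if $D.E\ge0$ for all lines $E$.
A nef class $D$ with $D^2>0$ is base point free and contains smooth connected
curves. If $t=-K.D$ and $g$ is their genus, then
\begin{equation}
\label{eqn:linear system}
D^2=2g-2+t,\qquad \dim|D|=g+t-1.
\end{equation}
The Hodge index theorem gives $D^2\le t^2/s$, which means $g\le G_s(t)$.

\begin{lem}
\label{lem:lower bound}
If $d>81$ and $\sigma(d,g)$ is defined, then
$\dim H(d,g)\ge d+g+12+2\sigma(d,g)$.
\end{lem}

\begin{proof}
Put $s=\sigma(d,g)$, and let $C\subset Y\subset\PP^s$ be as in the definition.
The projections $\PP^s\dashrightarrow\PP^3$ depend on $4s+3$ parameters.
A general one embeds $C$ and exhibits $Y$ as the normalization of its image
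$S$. If $s\le4$, then $Y$ has $10-2s$ moduli and finitely many automorphisms.
If $s\ge5$, then $Y$ is rigid and $\dim\operatorname{Aut}Y=2s-10$.
In both cases the surfaces $S$ depend on $2s+13$ parameters.
On each of them $C$ moves in a linear system of dimension $d+g-1$.
Finally, the image of $C$ determines $S$, because $d>s^2$.
\end{proof}

For $s\le7$, write $Y$ as the blow-up of $\PP^1\times\PP^1$ at $8-s$ points,
with rulings $F,F'$ and exceptional curves $E_i$.
To $D=kF'+bF-\sum m_iE_i$ we attach the integers
\[
k=D.F,\qquad t=-K.D=2k+2b-\sum m_i,\qquad x_i=k-2m_i.
\]
If $D'$ has coordinates $k',t',x_i'$, then a direct computation shows
\begin{equation}
\label{eqn:intersection}
4D.D'=2kt'+2k't-skk'-\sum x_ix_i'.
\end{equation}

\begin{lem}
\label{lem:classes}
Let $2\le s\le7$, and let $t,g$ be integers.
If odd integers $k,x_1,\dots,x_{8-s}$ satisfy
\[
\sum x_i^2=M_s(k,t):=4(k-1)t-sk^2-8(g-1),
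\]
then, up to the sign of $x_1$, the integers $k,t,x_i$ are the coordinates of
a class $D$ with $D^2=2g-2+t$.
\end{lem}

\begin{proof}
Put $m_i=(k-x_i)/2$. Changing the sign of $x_1$ changes the parity of $m_1$,
so we may assume that $b:=(t+\sum m_i)/2-k$ is an integer.
The value of $D^2$ follows from \eqref{eqn:intersection}.
\end{proof}

For odd $k$ we have $M_s(k,t)\equiv-s\pmod 8$. We shall combine this with
Gauss's theorem that every positive integer congruent to $3$ modulo $8$ is a
sum of three odd squares.

\begin{lem}
\label{lem:nef}
A class $D$ with coordinates $k,t,x_i$ is nef in each of the following cases.
\begin{enumerate}
\item $s\le6$, $t>0$ and $D^2\ge t^2/(s+1)$.
\item $s\le5$, $t\ge3k\ge9$, $|x_i|\le k$ for all $i$, and
$\sum x_i^2\le k^2+3$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $D.E=-m<0$ for a line $E$.
Then $D-mE$ is pulled back from the surface of degree $s+1$ obtained by
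contracting $E$. The Hodge index theorem there gives
$(s+1)(D^2+m^2)\le(t-m)^2$, which contradicts $(s+1)D^2\ge t^2$.

(2) Let $E$ be a line, with coordinates $k'\ge0$, $t'=1$ and $x_i'$.
By \eqref{eqn:intersection}, $\sum x_i'^2=4+4k'-sk'^2\le6$.
If $k'=0$, then one $x_i'$ is $\pm2$ and the others vanish, so
$4D.E=2k\mp2x_i\ge0$. If $k'\ge1$, then the Cauchy--Schwarz inequality gives
\[
4D.E=2k+k'(2t-sk)-\sum x_ix_i'\ge3k-\sqrt{6(k^2+3)}\ge0.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main1}, \ref{thm:main2} and \ref{thm:main3}}
\label{sec:proof}

We first show that every large component is filled by curves moving on
surfaces. We keep the notation of \S\ref{subsec:surfaces}.
A smooth curve $C\subset S$ not contained in $\Sing S$ is isomorphic to its
strict transform on $Y$, which we also denote by $C$.

\begin{prop}
\label{prop:surface}
Suppose that $g\ge33d$, and let $W$ be an irreducible component of $H(d,g)$ of
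dimension $w\ge g+d/2$.
Then there is an irreducible family $B$ of integral surfaces such that a
general $C\in W$ lies on a general $S\in B$, with $C\not\subset\Sing S$ and
$K.C<0$, and
\begin{align}
w&\le g-1-K.C+\dim B,\label{eqn:upper}\\
h^0(N)&\ge g-1-K.C+h^0(K+4H).\label{eqn:tangent}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1: construction of the surfaces.}
Let $W^\circ$ be the smooth locus of $W_{\mathrm{red}}$, and put
$m=\lfloor10d/3\rfloor$. Let $\mathcal C^m$ be the $m$-fold fiber product of
the universal curve over $W^\circ$, with its evaluation map
$\mathrm{ev}:\mathcal C^m\to(\PP^3)^m$.
Choose a dense open subset $\Omega\subset\mathcal C^m$ on which the $m$ points
are distinct and $\mathrm{ev}$ is smooth onto a smooth image.
At $(C,P)\in\Omega$, the kernel of $d\,\mathrm{ev}$ is the space
\[
T(-P)=\{\alpha\in T_{[C]}W^\circ\subset H^0(N)\ :\ \alpha|_P=0\}.
\]
Lemma~\ref{lem:unstable} applies to every $C\in W$.
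For general $P$ on $C$ we have $H^0(Q(-P))=0$, and hence
$T(-P)\subset H^0(A)$. Thus $T(-P)$ generates a subsheaf of $N$ of rank at most
one. This is a closed condition on $\Omega$, so it holds throughout $\Omega$.

Let $V$ be a component of a fiber of $\mathrm{ev}|_\Omega$.
It maps injectively to $W$, and $\dim V\ge w-2m>0$.
The map from the universal curve over $V$ to $\PP^3$ has differential of rank
at most two. Hence the curves of $V$ sweep out an integral surface, and a
general one is not contained in its singular locus.
As $V$ varies, these surfaces form a bounded family.

For each $s$, let $I_s$ be the variety of pairs $(C,S)$, where $C\in W$ and
$S$ is an integral surface of degree $s$ with $C\subset S$ and
$C\not\subset\Sing S$. Let $I_s'$ be the closed subset where the fiber of
$I_s\to|\OO_{\PP^3}(s)|$ has local dimension at least $w-2m$.
We have shown that some irreducible component $J$ of some $I_s'$ dominates
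$W$. Let $B$ be a dense open subset of its image in $|\OO_{\PP^3}(s)|$.
Since $I'_s$ is a union of components of fibers, the general fibers of
$J\to B$ have dimension at least $w-2m$.

After shrinking $B$ and $J$, the surfaces $Y$ form a smooth family, and the
strict transforms of the curves form a flat family in it.
For general $(C,S)\in J$, the number $\ell:=h^0(\OO_C(C))$ therefore bounds
the fiber dimension of $J\to B$. We conclude that
\begin{equation}
\label{eqn:ell}
w\le\ell+\dim B,\qquad \ell\ge w-2m\ge g-7d+1.
\end{equation}

\emph{Step 2: numerical estimates.}
By Clifford's theorem and Riemann--Roch, \eqref{eqn:ell} implies
\[
C^2\ge2g-14d\ge52d,\qquad \kappa:=K.C=2g-2-C^2<14d.
\]
In particular $C$ is nef, and $(K+jH-C).C<0$ for $j\le4$. Hence
\begin{equation}
\label{eqn:restriction}
h^0(Y,K+jH)\le h^0(C,(K+jH)|_C)\qquad(j\le4).
\end{equation}
The class $C-(C^2/2d)H$ has positive square and positive intersection with
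$C$, so it lies in the positive cone. By the Hodge index theorem,
\begin{equation}
\label{eqn:Hodge}
s\le\frac{d^2}{C^2},\qquad
L.C\ge\frac{C^2}{2d}\,L.H\quad\text{for every nef class }L.
\end{equation}

\emph{Step 3: $\kappa$ is negative.}
Suppose that $\kappa\ge0$. Then $S$ is not a plane, so $K+2H$ is nef.
Put $h=h^0(K|_C)$. Then $\ell=g-1-\kappa+h$, and $\chi(\OO_Y)\le1+h$ by
\eqref{eqn:restriction}. By Lemma~\ref{lem:moduli}, \eqref{eqn:adjoint} and
\eqref{eqn:Hodge},
\[
\dim B\le\chi(\OO_Y)+2(K+2H).H+4s\le1+h+\frac{\kappa+3d}{13}.
\]
Consequently
\[
w\le g-\kappa+2h+\frac{\kappa+3d}{13}.
\]
If $\kappa\le2d$ we use Clifford's bound $2h\le\kappa+2$, and if $\kappa\ge2d$
we use the bound $3h\le\kappa+d$ of Lemma~\ref{lem:Castelnuovo}.
In both cases $w\le g+2+5d/13$.
Since $33d\le g<d^2/2$ forces $d>66$, this contradicts $w\ge g+d/2$.

Thus $\kappa<0$. Then $\ell=g-1-\kappa$, and \eqref{eqn:upper} follows from
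\eqref{eqn:ell}.

\emph{Step 4: the tangent space.}
The map $f$ is an immersion at a general point of $C$, so $\OO_C(C)$ is a
subsheaf of $N$. By \eqref{eqn:duality} and Riemann--Roch,
\[
h^0(N)\ge4d+h^0(\OO_C(C-4H))=g-1-\kappa+h^0(C,(K+4H)|_C).
\]
Together with \eqref{eqn:restriction}, this proves \eqref{eqn:tangent}.
\end{proof}

\begin{prop}
\label{prop:classification}
In Proposition~\ref{prop:surface}, suppose further that $g\le G_3$ and
$w\ge d+g+18$. Then one of the following holds.
\begin{enumerate}
\item $Y$ is a weak del Pezzo surface of degree $s\in\{3,\dots,9\}$, $H=-K$,
and $w\le d+g+12+2s$.
\item $(Y,H)=(\PP^2,\OO(2))$, $g=(d-2)(d-4)/8$, and $w\le g+3d/2+20$.
\item $Y$ is as in Lemma~\ref{lem:adjunction}\,(3), and with $k=C.F$ we have
\[
w\le g+2d+8-(k-6)(s+2\gamma-2).
\]
\end{enumerate}
In cases (2) and (3), the pair $(d,g)$ is exceptional.
\end{prop}

\begin{proof}
Since $C$ is nef and $K.C<0$, the surface $Y$ is birationally ruled.
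Hence $\chi(\OO_Y)\le1$ and $K^2\le9$. Moreover $C^2\ge2g-1>65d$.
We go through the cases of Lemma~\ref{lem:adjunction}.

Suppose that $K+H$ is nef and not numerically trivial.
Then $(K+H).H=2e$ for an integer $e\ge1$.
From $0\le(K+H)^2=K^2+4e-s$ we get $s\le4e+9$, and hence
\[
\dim B\le h^0(K+4H)\le1+4e+6s\le28e+55.
\]
By \eqref{eqn:Hodge} we have $(K+H).C>65e$. Now \eqref{eqn:upper} gives
\[
w<g+d+54-37e\le g+d+17,
\]
a contradiction.

If $K+H\equiv0$, then $Y$ is a weak del Pezzo surface and $H=-K$.
A general plane section of $S$ has geometric genus one, so $s\ge3$.
Thus (1) follows from \eqref{eqn:upper} and Lemma~\ref{lem:moduli}.

The case $(\PP^2,\OO(1))$ is excluded by $g\le G_3$.
In the case $(\PP^2,\OO(2))$, the curve $C\subset Y$ is a plane curve of
degree $d/2$, and $h^0(K+4H)=21$. This gives (2).

In the remaining case $C\equiv kH+(d-ks)F$. With $n=s+2\gamma-2$ we have
\[
C^2=2kd-k^2s,\qquad K.C=kn-2d,
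\]
and $h^0(K+4H)=6s+3\gamma-3\le6n+9$.
The bound in (3) follows from \eqref{eqn:upper}, and it implies $(k-6)n<d$.
Adjunction gives the formula for $g$ in \eqref{eqn:exceptional}.
Finally, $2g-1\le C^2<2kd$ gives $k\ge g/d$, and $C^2>0$ gives $k\le d$.
\end{proof}

We turn to the existence of curves.

\begin{proof}[\bf Proof of Theorem~\ref{thm:main2}]
(1) The Hodge index theorem gives $\sigma(d,g)\le s$ if $g>G_{s+1}$.
For the existence, choose an odd integer $k$ with $|k-2d/s|\le1$. Then
\begin{equation}
\label{eqn:square}
M_s(k,d)=8(G_s-g)-s(k-2d/s)^2\ge-s.
\end{equation}
If equality holds, then $g=G_s$ and $s$ divides $d$, and we take $D=-(d/s)K$.
Otherwise $M_s(k,d)-(5-s)$ is a positive integer congruent to $3$ modulo $8$.
Hence $M_s(k,d)$ is a sum of $8-s$ odd squares, of which $5-s$ equal $1$.
Lemma~\ref{lem:classes} gives a class $D$ of degree $d$ and genus $g$.
It is nef by Lemma~\ref{lem:nef}\,(1), as $g>G_{s+1}$ means $D^2>d^2/(s+1)$.

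(2) The assumptions force $d\ge288$.
Since $G_5-g\ge G_5-G_6=d^2/60$, the identity in \eqref{eqn:square} shows that
$M_5(k,d)\ge0$ for $d/4\le k\le2d/5$.
Let $k$ be the least positive odd integer with $M_5(k,d)\ge0$.
Then $k\le d/4+2\le d/3$. The inequality $M_5(k,d)\ge0$ also implies $k>2g/d$,
and so $k^2>8d$. By minimality,
\[
M_5(k,d)<M_5(k,d)-M_5(k-2,d)<8d<k^2.
\]
Write $M_5(k,d)$ as a sum of three odd squares.
Lemmas~\ref{lem:classes} and \ref{lem:nef}\,(2) then show that
$\sigma(d,g)\ge5$.

By blowing up general points, we see that $\sigma(d,g)\ge6$ if and only if the
sextic del Pezzo surface has a nef class of degree $d$ and genus $g$.
Regard this surface as $\PP^2$ blown up at three points.
For a class $(a;b_1,b_2,b_3)$ of degree $d=3a-\sum b_i$ and genus $g$, we have
\begin{equation}
\label{eqn:ternary}
\Delta=d^2-6\Bigl(a^2-\sum b_i^2\Bigr)=(2u+v)^2+3v^2+3z^2,
\end{equation}
where $u=b_1-b_2$, $v=b_2-b_3$ and $z=a-\sum b_i$.
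The form $x^2+3y^2+3z^2$ represents exactly the non-negative integers which
are not a power of $9$ times a number congruent to $2$ modulo $3$
\cite[pp.~112--113]{Dickson}.
So $\sigma(d,g)=5$ if $\Delta$ is of this excluded form.

Otherwise write $\Delta=x^2+3y^2+3z^2$, noting that $\Delta=12(G_6-g)\ge0$.
Since $\Delta\equiv0$ or $3\pmod4$, we may assume that $x\equiv y\pmod2$.
Put $v=y$ and $u=(x-y)/2$. From $\Delta\equiv d^2\pmod6$ we get
$z\equiv d\pmod2$ and $u-v\equiv\pm d\pmod3$.
After possibly changing the sign of $(u,v)$, the integer $\beta=(d-3z)/2$
satisfies $\beta\equiv u-v\pmod3$. Set
\[
a=\beta+z,\qquad b_2=(\beta-u+v)/3,\qquad b_1=b_2+u,\qquad b_3=b_2-v.
\]
This class has degree $d$, and it has genus $g$ by \eqref{eqn:ternary}.
If $g>G_7$, then it is nef by Lemma~\ref{lem:nef}\,(1), and
$\sigma(d,g)=6$.
\end{proof}

For smaller genera we use other embeddings of the same surfaces.

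\begin{lem}
\label{lem:low genus}
If $33d\le g\le\sqrt2\,d^{3/2}$, then $\dim H(d,g)$ exceeds both $g+d/2$ and
$d+g-8d^2/g$.
\end{lem}

\begin{proof}
The assumptions imply $d\ge545$ and $g\le d^2/16$. Put
\[
\lambda(k)=\frac{4(g-1)+3k^2}{2(k-1)},
\qquad\text{so that}\qquad
M_5(k,t)=k^2-4(k-1)(\lambda(k)-t).
\]
If $3g/d\le k-1<3g/d+2$, then $\lambda(k)<2d/3+9g/(2d)+15/2<d$.
Hence there is a least odd $k\ge3$ with $\lambda(k)<d$, and it satisfies
$k<3g/d+3$. From $\lambda(k)<d$ we also get $k-1>2g/d$.
By minimality $\lambda(k-2)\ge d$, and therefore
\[
\lambda(k)\ge\frac{k-3}{k-1}\,d>d-\frac{d^2}{g}.
\]
Choose $t\equiv d\pmod k$ with $\lambda(k)-k<t\le\lambda(k)$.
Then $d=t+ek$ with $e\ge1$, and
\begin{equation}
\label{eqn:t}
t>d-\frac{d^2}g-\frac{3g}d-3>\frac{3d}4>3k.
\end{equation}

We have $-3(k^2-1)<M_5(k,t)\le k^2$. Hence for some $j\in\{0,1,2,3\}$ the
integer $M_5(k,t)+j(k^2-1)$ lies between $0$ and $k^2$.
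It is congruent to $3$ modulo $8$, so it equals $x_1^2+x_2^2+x_3^2$ with all
$x_i$ odd. Thus $M_{5-j}(k,t)=x_1^2+x_2^2+x_3^2+j$.
By Lemmas~\ref{lem:classes} and \ref{lem:nef}\,(2), a del Pezzo surface $Y$ of
degree $5-j$ has a nef class $D$ of genus $g$ with $-K.D=t$ and $D.F=k$.

The divisor $-K+eF$ has degree $d$ on $D$, and it is very ample by Reider's
theorem \cite{Reider}. Indeed, $L=-2K+eF$ is nef with $L^2\ge16$, and a nonzero
effective divisor $E$ has $L.E\ge2$. Equality forces $-K.E=1$, so that $E^2$ is
odd, whereas Reider's obstruction with $L.E=2$ has $E^2=0$.
A general projection to $\PP^3$ is birational on $Y$ and embeds a general
member of $|D|$. Thus $\dim H(d,g)\ge g+t-1$ by \eqref{eqn:linear system}.
The lemma follows from \eqref{eqn:t}, since $3g/d\le6d^2/g$ and $4<d^2/g$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main1}]
Let $W$ be a component of dimension $w\ge d+g+18$, with general member $C$.
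As $(d,g)$ is not exceptional, we are in case (1) of
Proposition~\ref{prop:classification}.
The surface $Y$ is $\PP^1\times\PP^1$, the Hirzebruch surface $\mathbb F_2$, or
an iterated blow-up of $\PP^2$, so it deforms to a del Pezzo surface of degree
$s$. The line bundle $\OO_Y(C)$ extends along the deformation.
By Kawamata--Viehweg vanishing, $H^1(Y,C)=H^1(Y,-K)=0$, so the curve $C$ and
the four sections defining $f$ extend as well.
Thus $C$ is a limit of isomorphic projections of curves on del Pezzo surfaces
of degree $s$. Since $C$ is general and such projections form a constructible
set, a general member of $W$ is one of them.
In particular $\sigma(d,g)$ is defined, and
\[
w\le d+g+12+2s\le d+g+12+2\sigma(d,g).
\]
The assumption $33d\le g\le G_3$ implies $d>81$, so (1) follows from
Lemma~\ref{lem:lower bound}.

If $\sigma(d,g)$ is not defined, then there is no such $W$.
Moreover $g<\sqrt2\,d^{3/2}$ by Theorem~\ref{thm:main2}, and (2) follows from
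Lemma~\ref{lem:low genus}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main3}]
(1) The lower bound follows from Lemma~\ref{lem:low genus} if
$g\le\sqrt2\,d^{3/2}$, and from Theorem~\ref{thm:main2} and
Lemma~\ref{lem:lower bound} otherwise.
Let $W$ be a component of dimension $w\ge g+d/2$, and take $B$ and $S$ as in
Proposition~\ref{prop:surface}. For general $C\in W$ we have
\begin{equation}
\label{eqn:excess}
h^0(N)-w\ge h^0(K+4H)-\dim B.
\end{equation}
If $H(d,g)$ is generically reduced along $W$, then the left hand side is zero,
and $S$ is smooth by Lemma~\ref{lem:moduli}.
Then $K.C=(s-4)d$ is negative, so $s\le3$, and $s\ne1$ since $g\le G_3$.

(2) Here $\sigma(d,g)\ge4$ by Theorem~\ref{thm:main2}, so a component $W$ of
maximal dimension has $w\ge d+g+20$.
The assumption on $g$ says that $S$ is not a smooth quadric.
If $S$ were a smooth cubic, then \eqref{eqn:upper} would give $w\le d+g+18$.
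Hence $W$ is generically non-reduced by the proof of (1).
\end{proof}

\begin{rmk}
\label{rmk:count}
Fix $d$ and $g_0\ge33d$. For each $k$ with $g_0/d\le k\le d$, the inequality in
\eqref{eqn:exceptional} implies $s+2\gamma-2<2d/k$, which leaves at most
$6d^2/k^2$ pairs $(s,\gamma)$. Summing over $k$, we find at most $7d^3/g_0+1$
exceptional genera $g\ge g_0$. With $g_0=\sqrt2\,d^{3/2}$, this shows that
Theorem~\ref{thm:main1}\,(1) applies to all but $O(d^{3/2})$ values of
$g\le G_3$.
\end{rmk}

\begin{rmk}
\label{rmk:earlier}
The closest earlier results are those of \cite{Kleppe,Ellia,DP}.
In particular, Dolcetti and Pareschi found non-reduced components of dimension
$d+g+20$ in the range where $g\le G_4$ and the genus forces every curve onto a
quartic surface, roughly $d^2/10<g<d^2/8$.
A non-reduced component of curves on ruled cubic surfaces already appears in
\cite{GP}.
Proving non-reducedness by comparing a maximal family with its tangent space
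is Mumford's method \cite{Mumford}.
The relation between normal bundles and curves through general points is
studied in \cite{Perrin}. The principle that large families of curves come from
subvarieties which are special for adjunction also occurs, for rational curves,
in \cite{LT}.
\end{rmk}

\section{Examples}
\label{sec:examples}

In the situation of Theorem~\ref{thm:main1}\,(1), we have
$h^0(K+4H)=6\sigma+1$. By \eqref{eqn:excess}, a general member of a component
of maximal dimension therefore satisfies
\[
h^0(N)-\dim H(d,g)\ge4(\sigma-3).
\]
The right hand side is the number of pinch points of a general projection of
the del Pezzo surface to $\PP^3$.

\begin{ex}
The equation in \eqref{eqn:exceptional} implies that $k$ divides $2(g+d-1)$.
If $g=(d-2)(d-4)/8$, then $g+d-1$ is a triangular number.
Hence a pair with $g\ge33d$ is not exceptional when $g+d-1$ is prime.
For $d=1000$ we have $\Delta\equiv1\pmod3$, and the integer parts of
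$G_3,\dots,G_7$ are $166167$, $124501$, $99501$, $82834$ and $70929$.
In each of the following cases $g+999$ is prime.
\[
\begin{array}{c|c|c|c}
g&\sigma(1000,g)&\dim H(1000,g)&4(\sigma-3)\\ \hline
130072&3&131090&0\\
103730&4&104750&4\\
98992&5&100014&8\\
80800&6&81824&12
\end{array}
\]
In the last three cases, all components of maximal dimension are generically
non-reduced.
\end{ex}

\begin{ex}
Suppose that $33d\le g\le G_3$ and $g=(k-1)(d-k-1)$.
The curves of type $(k,d-k)$ on smooth quadrics $S$ form a family of dimension
$g+2d+8$. For such a curve,
\[
h^0(N)\le h^0(N_{C/S})+h^0(\OO_C(2))=(g+2d-1)+9,
\]
so the family is dense in a generically smooth component.
By Proposition~\ref{prop:classification}, no component is larger.
Thus these genera have to be excluded from both Theorem~\ref{thm:main1} and
Theorem~\ref{thm:main3}\,(2).
\end{ex}

\begin{ex}
Let $Y\subset\PP^4$ be a smooth cubic scroll, and let $2k\le d$.
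A general curve in $|kH+(d-3k)F|$ is smooth, of degree $d$ and genus
$g=(k-1)(d-1)-3\binom k2$, and the linear system has dimension $g+2d-k-1$.
Suppose that $g\ge33d$. Projecting to $\PP^3$, we see that
$\dim H(d,g)>d+g+30$, so the formula of Theorem~\ref{thm:main1} again fails for
this exceptional pair.
If $g$ is not the genus of a curve of degree $d$ on a smooth quadric, then
Theorem~\ref{thm:main3}\,(1) shows that every component of maximal dimension is
generically non-reduced. This applies to such genera also when $g>G_4$.
\end{ex}

\begin{thebibliography}{99}

\bibitem{ACGH}
E.~Arbarello, M.~Cornalba, P.~A.~Griffiths and J.~Harris,
\emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem{Chen}
D.~Chen, On the dimension of the Hilbert scheme of curves,
\emph{Math. Res. Lett.} 16 (2009), 941--954.

\bibitem{Dickson}
L.~E.~Dickson, \emph{Modern elementary theory of numbers},
University of Chicago Press, 1939.

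\bibitem{DP}
A.~Dolcetti and G.~Pareschi, On linearly normal space curves,
\emph{Math. Z.} 198 (1988), 73--82.

\bibitem{Dolgachev}
I.~V.~Dolgachev, \emph{Classical algebraic geometry: a modern view},
Cambridge University Press, 2012.

\bibitem{Ein}
L.~Ein, Hilbert scheme of smooth space curves,
\emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 19 (1986), 469--478.

\bibitem{EH}
D.~Eisenbud and J.~Harris, The dimension of the Chow variety of curves,
\emph{Compositio Math.} 83 (1992), 291--310.

\bibitem{Ellia}
Ph.~Ellia, D'autres composantes non r\'eduites de $\mathrm{Hilb}\,\PP^3$,
\emph{Math. Ann.} 277 (1987), 433--446.

\bibitem{FH}
W.~Fulton and J.~Hansen, A connectedness theorem for projective varieties,
with applications to intersections and singularities of mappings,
\emph{Ann. of Math.} 110 (1979), 159--166.

\bibitem{GP}
L.~Gruson and C.~Peskine, Genre des courbes de l'espace projectif II,
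\emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 15 (1982), 401--418.

\bibitem{Halphen}
G.~Halphen, M\'emoire sur la classification des courbes gauches alg\'ebriques,
\emph{J. \'Ecole Polytechnique} 52 (1882), 1--200.

\bibitem{Kleppe}
J.~O.~Kleppe, Non-reduced components of the Hilbert scheme of smooth space
curves, in \emph{Space curves (Rocca di Papa, 1985)},
Lecture Notes in Math. 1266, Springer, 1987, 181--207.

\bibitem{KO}
J.~O.~Kleppe and J.~C.~Ottem, Components of the Hilbert scheme of space curves
on low-degree smooth surfaces, \emph{Internat. J. Math.} 26 (2015), 1550017.

\bibitem{Laz}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LT}
B.~Lehmann and S.~Tanimoto, Geometric Manin's conjecture and rational curves,
\emph{Compositio Math.} 155 (2019), 833--862.

\bibitem{Mumford}
D.~Mumford, Further pathologies in algebraic geometry,
\emph{Amer. J. Math.} 84 (1962), 642--648.

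\bibitem{Nagata}
M.~Nagata, On self-intersection number of a section on a ruled surface,
\emph{Nagoya Math. J.} 37 (1970), 191--196.

\bibitem{Noether}
M.~Noether, Zur Grundlegung der Theorie der algebraischen Raumcurven,
\emph{J. Reine Angew. Math.} 93 (1882), 271--318.

\bibitem{Perrin}
D.~Perrin, Courbes passant par $m$ points g\'en\'eraux de $\PP^3$,
\emph{M\'em. Soc. Math. France} 28--29 (1987).

\bibitem{Reider}
I.~Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces,
\emph{Ann. of Math.} 127 (1988), 309--316.

\end{thebibliography}

\end{document}
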